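\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{The direct summand theorem via complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Direct summand conjecture, complete intersection, big Cohen-Macaulay algebra, purity}
\subjclass{13D22, 13H05, 13C40}

\begin{abstract}
Y.~Andr\'e proved M.~Hochster's conjecture that a regular ring is a direct summand of each of its finite extensions. We give a short proof within classical commutative algebra, using no perfectoid rings, prisms or almost mathematics. The main point is that the nilpotent elements of a local complete intersection become divisible by any prescribed power of $p$ in another complete intersection, finite over the first and of the same dimension. This is shown by writing down the equations and counting them. The same construction yields big Cohen-Macaulay algebras.
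\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction.}

\subsection{}
The subject of this paper is the following statement, conjectured by M.~Hochster \cite{H1} and proved by Y.~Andr\'e in 2016 \cite{A2}.

\begin{thm}\label{T1}
Let $R$ be a regular noetherian commutative ring, and let $S$ be a commutative ring containing $R$ and finite as an $R$-module. Then $R$ is a direct summand of the $R$-module $S$.
\end{thm}

We prove it for all regular rings, ramified or not. The deepest results we use are Cohen's structure theorem, the Auslander-Buchsbaum formula and Matlis duality, and every ring that occurs in the proof is noetherian.

\subsection{}
Hochster settled the case where $R$ contains a field \cite{H1}, and R.~Heitmann the case of dimension $3$ \cite{He}. Andr\'e's proof starts from Hochster's reduction to unramified rings \cite{H2}. It rests on two results about perfectoid algebras: the Abhyankar lemma of \cite{A1}, and the ``flatness lemma'', which allows one to adjoin all $p$-power roots of an element while remaining perfectoid and almost flat.

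B.~Bhatt \cite{Bh} replaced the first of these by the almost purity theorem and a quantitative Riemann extension theorem. L.~Ma \cite{Ma}, following an idea of \cite{A3}, then showed that the flatness lemma is enough; his is the simplest earlier proof known to us. There is also a quick deduction from the prismatic theory of \cite{BS}, due to L.~Tang \cite{T}. See \cite{Do} for a survey. All these proofs depend on perfectoid theory.\footnote{A different approach, without almost mathematics, was announced in the preprint \cite{Du}. We know of no published version, and make no use of it.}

\subsection{}\label{strategy}
Our argument is easiest to describe in characteristic $p$. Let $A=k[[t_1,\dots,t_d]]$ with $k$ perfect, let $\m$ be its maximal ideal, and let $B$ be a finite extension domain. One has to rule out an ideal $I$ of $A$ and an element $x\in A\setminus I$ that lies in $IB$.

Splitting a suitable monic polynomial produces a complete intersection $C$, finite and free over $A$, such that $B$ maps to $C/\p_j$ for each minimal prime $\p_j$. So $x\in IC+\p_j$. Pick $g_j\notin\p_j$ such that $g_j\p_j$ is nilpotent, and adjoin an $N$-th root $u_j$ of $g_j$. Then $u_j\p_j$ is still nilpotent, and a power of Frobenius kills it. We arrive at a finite free $A$-algebra $C_N$ with $u_jx\in IC_N$. Freeness forces $u_j\in\m C_N$, that is, $g_j=u_j^N$ lies in $\m^NC_N$. But the ideal generated by the $g_j$ contains a nonzero element of $A$, which cannot lie in $\m^N$ for all $N$.

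\subsection{}
Frobenius was used only to kill nilpotents while keeping the algebra free over $A$. In mixed characteristic it is enough to make the nilpotents divisible by a high power of $p$, and this can be done by hand.

Write $C$ as the quotient of a power series ring by a regular sequence $f_1,\dots,f_c$. Let $q$ be a power of $p$. After extracting roots of $p$ and of the variables, one has $f_i=F_i^q-ph_i$. Replace each equation $f_i=0$ by the two equations
\[
z_i^q=h_i,\qquad F_i=p^{1/q}z_i .
\]
Together they imply $f_i=0$. We have added as many variables as equations, so the new ring is again a complete intersection, finite over $A$, and is therefore free over $A$. In it, every $w\in C$ with $w^q=0$ is divisible by $p^{1/q}$ (Lemma \ref{key}). One divides and repeats (Theorem \ref{T3}).

\subsection{}
Several of these ideas have earlier sources. Viewing a domain as a component of a complete intersection, and isolating that component by roots of an element $g$, is the method of \cite{A3} and \cite{Ma}. Complete intersections were brought to bear on the problem much earlier, in \cite{SS}. The concluding use of Krull's intersection theorem is as in \cite{A2} and \cite{Bh}, and is familiar from tight closure theory.

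Theorem \ref{T3} takes the place of the flatness lemma. Its closest relatives are the ind-syntomic forms of that lemma, due to Bhatt and Scholze \cite[Th.~7.14, Rem.~7.15]{BS} and, building on work of Gabber and Ramero, to \v Cesnavi\v cius and Scholze \cite[Th.~2.3.4]{CS}. Fractions such as $F_i/p^{1/q}$ occur in P.~Roberts's root closure \cite{Ro} and in the $p$-integral closures used in \cite{CS}. What we have not found in the literature is the finite construction of Lemma \ref{key}, and the observation that it makes the passage to a perfectoid limit unnecessary. None of the results just mentioned is used below.

\subsection{}
Combined with a product construction due to O.~Gabber, the algebras $C_N$ also give the second theorem of \cite{A2}.

\begin{thm}\label{T2}
Every complete noetherian local domain of residue characteristic $p>0$ has an algebra in which each of its systems of parameters is a regular sequence.
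\end{thm}

Theorem \ref{T1} is proved in \S\S\ref{prel}--\ref{appl}, with two standard reductions recalled and proved in the appendix. Theorem \ref{T2} is proved in \S\ref{CM} and is not needed for Theorem \ref{T1}.

\section{Preliminaries.}\label{prel}

\subsection{}\label{facts}
By a \emph{complete intersection} we mean a complete noetherian local ring which is the quotient of a regular local ring by a regular sequence. We use the following textbook facts.

\begin{itemize}
\item[(i)] A complete intersection is Cohen-Macaulay. If its quotient by $c$ elements of the maximal ideal has dimension smaller by $c$, these elements form a regular sequence, and the quotient is a complete intersection \cite[Th.~17.4 and \S21]{Mat}.
\item[(ii)] The kernel of any surjection from a regular local ring onto a complete intersection is generated by a regular sequence \cite[Th.~21.2]{Mat}.
\item[(iii)] A finite algebra over a complete noetherian local ring is a finite product of complete local rings, its \emph{local factors} \cite[Th.~8.15]{Mat}.
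\item[(iv)] A complete noetherian local ring with perfect residue field $k$ of characteristic $p$ receives a local homomorphism from the Witt ring $W(k)$ that induces the identity of $k$ \cite[\S29]{Mat}.
\end{itemize}

\begin{lemma}\label{roots}
Let $C$ be a complete intersection and $\Phi\in C[Z]$ a monic polynomial of positive degree. Then $\Phi$ has a root in a complete intersection $C'$ which is a finite free $C$-algebra. In particular $\dim C'=\dim C$.
\end{lemma}

\begin{proof}
Take for $C'$ a local factor of $C[Z]/(\Phi)$. It is a direct summand of a finite free module over the local ring $C$, hence free. Write $C=Q/(f_1,\dots,f_c)$ with $Q$ regular local and $(f_i)$ a regular sequence, and lift $\Phi$ to $\tilde\Phi\in Q[Z]$. Then $C'$ is the quotient of a local ring of $Q[Z]$ by $f_1,\dots,f_c,\tilde\Phi$. This sequence is regular, because a monic polynomial is not a zero divisor in $C[Z]$.
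\end{proof}

\subsection{}\label{setting}
In \S\S\ref{prel}--\ref{appl}, $(A,\m)$ denotes a complete regular local ring of dimension $d$ whose residue field is perfect of characteristic $p>0$. We allow $p=0$ in $A$.

\begin{defn}
A \emph{cover} is a finite $A$-algebra which is a complete intersection of dimension $d$. A morphism of covers is a homomorphism of $A$-algebras, not necessarily injective.
\end{defn}

Thus $A$ is a cover, and Lemma \ref{roots} applied to a cover gives a cover.

\begin{lemma}\label{free}
A cover $C$ is a nonzero free $A$-module. Consequently the nonzero elements of $A$ are not zero divisors in $C$, and for every ideal $I\subset A$ and every $x\in A$,
\[
A\cap IC=I,\qquad (IC:_Cx)=(I:_Ax)\,C .
\]
\end{lemma}

\begin{proof}
A system of parameters of $A$ is a system of parameters of the Cohen-Macaulay ring $C$. So the $A$-module $C$ has depth $d$, and it is free by the Auslander-Buchsbaum formula \cite[Th.~19.1]{Mat}. Since $1\notin\m C$, there is a basis containing $1$, and the other assertions are read off in this basis.
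\end{proof}

\section{``Kummer'' extensions of complete intersections.}

\subsection{}
The following lemma is our substitute for Frobenius.

\begin{lemma}\label{key}
Suppose that $p\neq0$ in $A$. Let $q$ be a power of $p$, and let $C$ be a cover containing an element $\pi$ with $\pi^q=p$. There is a morphism of covers $C\to C'$ that sends every $w\in C$ with $w^q=0$ into $\pi C'$.
\end{lemma}

\begin{proof}
The residue field $k$ of $C$ is finite over that of $A$, hence perfect. By \ref{facts}\,(iv), the discrete valuation ring $V=W(k)[X]/(X^q-p)$ maps to $C$ by $X\mapsto\pi$. We write $\pi$ also for the class of $X$ in $V$. Sending variables to generators of the maximal ideal of $C$ and using \ref{facts}\,(ii), we get a presentation
\[
C=Q/(f_1,\dots,f_c),\qquad Q=V[[x_1,\dots,x_n]],\qquad \dim Q=d+c .
\]
The ring
\[
Q'=V[\pi^{1/q}][[x_1^{1/q},\dots,x_n^{1/q}]]
\]
is complete regular local, and finite free over $Q$. It has two properties.

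\smallskip
$a)$ \emph{Every element of $Q$ is congruent modulo $pQ'$ to the $q$-th power of an element of $Q'$.} Indeed, its image in
$Q'/pQ'=k[[\pi^{1/q},x_1^{1/q},\dots,x_n^{1/q}]]/(\pi^q)$
is a power series in $\pi,x_1,\dots,x_n$, and $k$ is perfect.

\smallskip
$b)$ \emph{If $y\in Q'$ and $y^q\in pQ'$, then $y\in\pi Q'$.} Indeed, $(y/\pi)^q\in Q'$ and $Q'$ is normal.

\smallskip
Using $a)$, write
\[
f_i=F_i^q-ph_i,\qquad F_i,h_i\in Q'\quad(1\le i\le c).
\]
Lemma \ref{roots}, applied $c$ times, gives a complete intersection $T$ of dimension $d+c$, finite over $Q'$, with elements $z_i$ such that $z_i^q=h_i$. Put
\[
C'=T/(F_1-\pi z_1,\ \dots,\ F_c-\pi z_c).
\]

We check that $C'$ is a cover. Since $\pi^q=p$ and $F_i^q=f_i+ph_i$ lie in the maximal ideal of $T$, so do the $c$ elements $F_i-\pi z_i$. Hence $C'$ is a local ring of dimension at least $d$. In $C'$ we have
\[
f_i=(\pi z_i)^q-ph_i=p\,(z_i^q-h_i)=0 .
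\]
So the finite homomorphism $Q\to C'$ factors through $C$. This makes $C'$ a finite $C$-algebra, hence a finite $A$-algebra, and shows that $\dim C'\le d$. By \ref{facts}\,(i), $C'$ is a complete intersection of dimension $d$.

Now let $w\in C$ satisfy $w^q=0$, and lift it to $y\in Q$. Then $y^q=\sum a_if_i$ with $a_i\in Q$. By $a)$, choose $\alpha_i\in Q'$ with $\alpha_i^q\equiv a_i$ modulo $pQ'$. We obtain
\[
\Bigl(y-\sum\alpha_iF_i\Bigr)^q\equiv y^q-\sum a_if_i=0\pmod{pQ'} .
\]
By $b)$, $y\in(\pi,F_1,\dots,F_c)Q'$. Since $F_i=\pi z_i$ in $C'$, the image of $w$ lies in $\pi C'$.
\end{proof}

\subsection{}
The ring $C'$ satisfies the same hypotheses as $C$, so the lemma can be iterated.

\begin{thm}\label{T3}
For every cover $C$ and every $N\ge1$, there is a morphism of covers $C\to C'$ that sends all nilpotent elements of $C$ into $p^NC'$.
\end{thm}

\begin{proof}
Since $C$ is noetherian, there is a power $q$ of $p$ such that $w^q=0$ for every nilpotent $w\in C$.

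If $p=0$ in $A$, let $C'$ be the ring $C$, regarded as a $C$-algebra through $w\mapsto w^q$. This map is finite, because $C$ is a quotient of a power series ring over a perfect field. So $C'$ is a cover, and the nilpotents of $C$ map to $0$.

Suppose that $p\ne0$ in $A$. By Lemma \ref{roots}, $C$ maps to a cover $C^{(0)}$ containing a $q$-th root $\pi$ of $p$. Applying Lemma \ref{key} repeatedly, always with the same $q$ and with the image of the same $\pi$, we get morphisms of covers
\[
C^{(0)}\to C^{(1)}\to C^{(2)}\to\cdots .
\]
Let $w\in C$ be nilpotent. We show by induction on $r\ge 0$ that its image in $C^{(r)}$ lies in $\pi^rC^{(r)}$. If $w=\pi^rv$ in $C^{(r)}$, then $p^rv^q=w^q=0$. By Lemma \ref{free}, $v^q=0$, so $v$ maps into $\pi C^{(r+1)}$. This completes the induction, and we take $C'=C^{(qN)}$.
\end{proof}

\begin{rem}
If $C$ is not reduced and $N$ is large, $C\to C'$ cannot be flat. Only flatness over $A$ is needed, and it comes from the dimension count in Lemma \ref{key}.
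\end{rem}

\section{Application to finite extensions.}\label{appl}

\subsection{}\label{split}
Let $B$ be a domain which is a finite extension of $A$. Write $B=A[b_1,\dots,b_m]$, and choose a monic polynomial $\Phi\in A[Z]$ vanishing at all the $b_i$. By repeated use of Lemma \ref{roots}, there is a cover $C$ over which $\Phi$ is a product of monic linear factors. Let $\p_1,\dots,\p_s$ be the minimal primes of $C$. For each $j$, choose $g_j\in C\setminus\p_j$ lying in all the $\p_i$ with $i\ne j$. Then the elements of $g_j\p_j$ are nilpotent.

\begin{lemma}\label{comp}
\begin{enumerate}
\item For each $j$ there is a homomorphism of $A$-algebras $B\to C/\p_j$.
\item The ideal $J=(g_1,\dots,g_s)$ of $C$ contains a nonzero element $a$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The minimal prime $\p_j$ consists of zero divisors, so $A\cap\p_j=0$ by Lemma \ref{free}. Thus $\Frac(C/\p_j)$ is an extension of $\Frac A$ in which $\Phi$ splits. As $\Frac B$ is generated over $\Frac A$ by roots of $\Phi$, it embeds in this extension. The embedding sends each $b_i$ to a root of $\Phi$, and all these roots lie in $C/\p_j$.

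(2) The ideal $J$ lies in no minimal prime of $C$. So $C/J$ is zero or has dimension less than $d$, and the finite map $A\to C/J$ is not injective.
\end{proof}

\subsection{}\label{CN}
Fix $C$, the $g_j$ and $a$. Let $N\ge1$. By Lemma \ref{roots}, $C$ maps to a cover in which each $g_j$ has an $N$-th root $u_{j,N}$. For $w\in\p_j$, the element $u_{j,N}w$ of this cover is nilpotent, since its $N$-th power is $g_jw^N$. Applying Theorem \ref{T3} to this cover, we get a morphism of covers $C\to C_N$ such that, in $C_N$,
\begin{equation}\label{main}
u_{j,N}^N=g_j\qquad\text{and}\qquad u_{j,N}\,\p_j\subset p^NC_N\qquad(1\le j\le s).
\end{equation}

\begin{prop}\label{contr}
For every $\m$-primary ideal $I$ of $A$, one has $A\cap IB=I$.
\end{prop}

\begin{proof}
Suppose that $x\in A\cap IB$ and $x\notin I$, so that $(I:_Ax)\subset\m$. By Krull's intersection theorem, we can choose $N$ with $a\notin\m^N$ and $p^N\in I$.

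For each $j$, Lemma \ref{comp}\,(1) gives $x\in IC+\p_j$. By \eqref{main},
\[
u_{j,N}\,x\in IC_N+p^NC_N=IC_N .
\]
By Lemma \ref{free}, $u_{j,N}\in(I:_Ax)C_N\subset\m C_N$. Taking $N$-th powers, we find $g_j\in\m^NC_N$ for all $j$. Hence $a\in A\cap\m^NC_N=\m^N$, a contradiction.
\end{proof}

\subsection{}
By Proposition \ref{contr} and Lemma \ref{matlis}, $A\to B$ has an $A$-linear retraction. By \S\ref{red}, the general case reduces to this one. This proves Theorem \ref{T1}. \qed

\section{Cohen-Macaulay algebras.}\label{CM}

\subsection{}\label{bal}
A sequence $t_1,\dots,t_d$ is \emph{weakly regular} on a module $M$ if each $t_i$ acts injectively on $M/(t_1,\dots,t_{i-1})M$. It is \emph{regular} if in addition $M\ne(t_1,\dots,t_d)M$. Weak regularity is preserved by products, filtered colimits and localization.

We use a theorem of Bartijn and Strooker \cite[Cor.~8.5.3]{BH}: if one system of parameters of a noetherian local ring is regular on a module $M$, then every system of parameters is regular on the completion of $M$ for the topology defined by the maximal ideal.

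\subsection{}
We prove Theorem \ref{T2}. The given domain $B_0$ is finite over a complete regular local subring $A_0$ \cite[Th.~29.4]{Mat}. Let $\underline t$ be a regular system of parameters of $A_0$. The construction of \S\ref{red}, applied to $A_0\subset B_0$, gives an extension $A\subset B$ as in \S\ref{split}, in which $B$ is a $B_0$-algebra and $\underline t$ is a regular system of parameters of $A$.

We now follow Gabber's idea of inverting, in a countable product, a sequence of higher and higher roots (his method is mentioned in \cite[\S3]{A3}). With the notation of \S\ref{CN}, consider the $C$-algebra
\[
D=\Bigl(\prod_{N\ge1}C_N\Bigr)\Big/\Bigl(\bigoplus_{N\ge1}C_N\Bigr)=\varinjlim_n\prod_{N\ge n}C_N
\]
and its elements $u_j=(u_{j,N})_N$. Each $C_N$ is free over $A$, so $\underline t$ is weakly regular on each $D[1/u_j]$.

It is regular on at least one of them. Otherwise there is an $r\ge1$ with $u_j^r\in\m D$ for all $j$, so that $u_{j,N}^r\in\m C_N$ for all $j$ and all large $N$. For $N=rn$ this gives $g_j\in\m^nC_N$. Hence $a\in\m^n$ for all large $n$, which is false.

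Fix such a $j$, and let $\hat D$ be the $\m$-adic completion of $D[1/u_j]$. By \S\ref{bal}, $\underline t$ is regular on $\hat D$. By \eqref{main}, $u_j\p_j\subset p^nD$ for every $n$, so $\p_j$ maps to zero in $\hat D$. By Lemma \ref{comp}\,(1), the $A$-algebra structure of $\hat D$ extends to $B$. Thus $\hat D$ is a $B_0$-algebra on which the system of parameters $\underline t$ of $B_0$ is regular. Applying \S\ref{bal} over $B_0$ finishes the proof. \qed

\section{Appendix: purity and change of base.}

The two reductions below are classical (cf.\ \cite{H1}). We include their proofs for completeness.

\subsection{From contracted ideals to a retraction.}

\begin{lemma}\label{matlis}
Let $(A,\m)$ be a complete regular local ring, and let $B$ be an extension ring such that $A\cap IB=I$ for all $\m$-primary ideals $I$. Then $A\to B$ has an $A$-linear retraction.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_d$ be a regular system of parameters. The module
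\[
E=H^d_\m(A)=\varinjlim_n A/(t_1^n,\dots,t_d^n)
\]
is an injective hull of the residue field, and $\End_A(E)=A$ because $A$ is complete \cite[\S\S3.2, 3.5]{BH}. By hypothesis, $E\to E\otimes_AB$ is a filtered colimit of injective maps, hence is injective. As $E$ is an injective module, this map has a retraction $\rho$. The map $B\to\End_A(E)=A$ given by $b\mapsto\rho(-\otimes b)$ is $A$-linear and sends $1$ to $1$.
\end{proof}

\subsection{Reduction to a complete local base.}\label{red}
Let $R\subset S$ be as in Theorem \ref{T1}. A retraction exists if and only if evaluation at $1$, $\Hom_R(S,R)\to R$, is surjective. Since $S$ is a finitely presented $R$-module, the formation of this map commutes with flat base change. It therefore suffices to find, for each maximal ideal $\mathfrak n$ of $R$, a faithfully flat $R_{\mathfrak n}$-algebra $A$ such that $A\to A\otimes_RS$ has a retraction.

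By \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA} followed by completion, there is a complete noetherian local ring $A$, flat over $R_{\mathfrak n}$, whose maximal ideal is $\mathfrak nA$ and whose residue field is an algebraic closure of $R/\mathfrak n$. It has the same dimension as $R_{\mathfrak n}$, so it is regular. The map $A\to A\otimes_RS$ is finite and injective, so $A\otimes_RS$ has a prime ideal lying over $(0)$. The quotient $B$ by this prime is a domain and a finite extension of $A$. A retraction $B\to A$ gives a retraction $A\otimes_RS\to A$ by composition.

If the residue field has characteristic $0$, the degree of $\Frac B$ over $\Frac A$ is a unit of $A$. The trace maps $B$ into the normal ring $A$, and dividing it by the degree gives a retraction. If the residue field has characteristic $p>0$, then $A$ and $B$ are as in \S\ref{setting} and \S\ref{split}.

\end{document}
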